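\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A Constant-Factor Approximation for Full and Partial\\ Vertex Guarding of Simple Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the art gallery problem with vertex guards and its partial covering version. The input is a simple polygon, and the task is to choose the fewest vertices that see all of it, a prescribed area of it, or a prescribed number of given points in general position. We give a deterministic polynomial-time constant-factor approximation for these problems. For full guarding, such an algorithm was conjectured by Ghosh in 1987, and the best published ratio we know of is $O(\log\log \OPT)$. We also show that no constant ratio holds relative to the natural LP. Its integrality gap is $O(\log^*\OPT)$ but unbounded, so visibility in simple polygons does not admit $\varepsilon$-nets of size $O(1/\varepsilon)$.
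\end{abstract}

\section{Introduction}

Set Cover asks for the fewest sets from a given family that together contain every element. Partial Set Cover asks only that a quota of the elements be covered. Both have logarithmic approximation thresholds in general, and a central question in computational geometry is which geometric set systems allow a constant ratio.

One of the oldest cases is the art gallery problem. Two points of a closed simple polygon $P$ \emph{see} each other if the segment joining them lies in $P$. In Vertex Guarding we seek a smallest set of vertices such that each point of $P$ is seen by one of them. Ghosh \cite{Ghosh} gave an $O(\log n)$ approximation for $n$-vertex polygons in 1987 and conjectured that a constant ratio is possible. The problem is APX-hard, and it is as hard as general Set Cover if holes are allowed \cite{ESW}.

Most progress has come from the Set Cover LP and $\varepsilon$-nets \cite{BG}. Visibility in a simple polygon has bounded VC-dimension \cite{KM,Valtr}, which leads to the ratio $O(\log\OPT)$ \cite{EH}. King and Kirkpatrick \cite{KK} constructed nets of size $O(\frac1\varepsilon\log\log\frac1\varepsilon)$ and obtained $O(\log\log\OPT)$. Constant ratios are known for special shapes, such as terrains \cite{Terrain} and polygons weakly visible from an edge \cite{BGR,AFK}. A preprint of Bhattacharya, Ghosh and Pal \cite{BGP} announces constant ratios for guarding all vertices, the whole boundary, or the whole of a simple polygon. We know of no refereed version, have not verified its analysis, and use nothing from it. Its announced results do not cover quotas, arbitrary target sets, or the integrality gap.

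For partial covering, Inamdar and Varadarajan \cite{IV} showed that rounding the Set Cover LP within a factor $\beta$, on every subset of the elements, gives a $(2\beta+2)$-approximation. Together with \cite{KK}, this gives $O(\log\log n)$ for partial guarding. A constant ratio by this route would need a bounded integrality gap.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Vertex guards in a simple polygon & Published bound & This article\\ \hline
Ratio for full guarding & $O(\log\log\OPT)$ \cite{KK} & $O(1)$\\
Ratio for partial guarding & $O(\log\log n)$ \cite{IV,KK} & $O(1)$\\
Integrality gap of the LP & $O(\log\log\OPT)$ \cite{KK} & $O(\log^*\OPT)$, unbounded\\ \hline
\end{tabular}
\caption{Summary of the results. For the first row, see also the preprint \cite{BGP}.}
\end{table}

\paragraph{Our Results and Techniques.}
Polygons have rational coordinates and may have collinear vertices and straight angles. A point is \emph{generic} if it lies in the interior of $P$ and on no line through two vertices. In \emph{Partial Vertex Guarding} we are given $P$, a finite set $X$ of generic \emph{targets} with integer profits $c_p\ge0$, and an integer quota $K$. We want the fewest vertices that see targets of total profit at least $K$.

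\begin{theorem}\label{thm:main}
Partial Vertex Guarding has a deterministic polynomial-time $O(1)$-approximation.
\end{theorem}

The constant is absolute, and we have not tried to make it small. The theorem covers the following problems.
\begin{enumerate}
\item \emph{Guarding the whole polygon.} The lines through pairs of vertices cut $P$ into $O(n^4)$ open cells, and all points of a cell see the same vertices. Take one target of profit $1$ in each cell and let $K=|X|$. Visibility regions are closed, so any set that sees $X$ sees all of $P$. This proves Ghosh's conjecture for vertex guards.
\item \emph{Guarding a prescribed area.} Use the same targets, with profits proportional to the areas of their cells.
\item \emph{Further guard positions.} Any finite set of boundary points can be allowed in addition to the vertices, by declaring these points to be vertices.
\end{enumerate}

Our second result shows that the algorithm has to go beyond the LP.

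\begin{theorem}\label{thm:gap}
The integrality gap of the Vertex Guarding LP is $O(\log^*\OPT)$. For every $g$ there is a simple polygon on which it is at least $g$.
\end{theorem}

So the reduction of \cite{IV} cannot give Theorem~\ref{thm:main}. Neither can an analysis that bounds $\OPT$ from below by a set of witness points of which each vertex sees $O(1)$, since such a set gives a dual LP solution.

The main idea is that the integrality gap is confined to tiny, independent parts of the polygon. From a fractional solution of value $\mu$ we find $O(\mu)$ guards such that the remaining targets split into subproblems with disjoint sets of useful vertices, each of fractional value $O(\log\log\mu)$. The geometric ingredient is a linear-size net for the points that see a given diagonal. As in \cite{KK}, we cut the boundary into fragments and choose extremal guards, but here each fragment needs only four of them. The subproblems are then solved by a parameterized constant-factor approximation that uses only bounded VC-dimension. To meet a quota, we use the distinction between deep and shallow elements from \cite{IV} inside a round-or-cut scheme \cite{CFLP}.

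Section~\ref{sec:prelim} gives the LP and the tools we use. Section~\ref{sec:pre} splits the instance into small parts, Section~\ref{sec:round} proves Theorem~\ref{thm:main}, and Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{LP Formulation.}
Let $V$ be the vertex set of $P$, let $n=|V|$, and let $N(p)$ be the set of vertices seen by $p$. We write $x(S)=\sum_{v\in S}x_v$. The Vertex Guarding LP is
\[
\text{minimize } x(V)\quad\text{subject to}\quad x(N(p))\ge1\ \ (p\in P),\qquad x\ge0 .
\]
By the first application above, the constraints of generic points imply all the others. For any $x\ge 0$, a generic point $p$ is \emph{$x$-deep} if $x(N(p))\ge1$.

\paragraph{Visibility.}
We write $(a,b)$ and $[a,b]$ for the open and closed counterclockwise boundary arcs from $a$ to $b$. We use the following standard facts about shortest paths and visibility polygons (see \cite{GhoshBook}).
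\begin{enumerate}
\item[(V1)] Any $a,b\in P$ are joined by a unique shortest path $\pi(a,b)$ in $P$, and every locally shortest path is shortest. A subpolygon cut out by diagonals has the same shortest paths and visibility relation as $P$.
\item[(V2)] If $p$ sees $a$ and $b$, then $\pi(a,b)$ lies in the triangle $pab$, and $p$ sees all of it.
\item[(V3)] For generic $p$, the counterclockwise order of $N(p)$ around $p$ is its order along the boundary. For distinct $f,f'\in N(p)$, the path $fpf'$ separates $(f,f')$ from $(f',f)$ in $P$.
\item[(V4)] Let $p$ be generic, and let $b$ follow $a$ in $N(p)$. All rays from $p$ strictly between $a$ and $b$ first hit the same edge. Let $a'$ and $b'$ be the points where the rays through $a$ and $b$ meet this edge. Then $p$ sees $[a',b']$ and no point of the possibly empty arcs $(a,a')$ and $(b',b)$. If $a'\ne a$, both edges at $a$ lie to the right of the directed line $pa$, and $aa'$ cuts off a pocket that is hidden from $p$. For each vertex $w\in(a,a')$, the path $\pi(p,w)$ starts with $pa$ and turns right into this pocket. We say that $w$ is \emph{right-hidden by $a$}. Symmetrically, the vertices in $(b',b)$ are \emph{left-hidden by $b$}.
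\end{enumerate}

\paragraph{Other Tools.}
\begin{enumerate}
\item[(T1)] The visibility regions of the points of a simple polygon have VC-dimension at most $23$ \cite{Valtr}. By the Sauer--Shelah lemma, there are at most $(|U|+1)^{23}$ different sets $N(p)\cap U$ for any $U\subseteq V$. By the packing lemma \cite{Haussler}, for any probability measure on the targets, a family of visibility regions whose pairwise symmetric differences have measure above $\eta$ has $O(\eta^{-23})$ members.
\item[(T2)] Suppose that a procedure, given a rational point, either stops or returns a linear inequality of polynomially bounded bit length that the point violates. Then the ellipsoid method makes polynomially many queries, each of polynomial length, after which either the procedure has stopped or the returned inequalities have no common solution \cite{GLS}.
\end{enumerate}

\section{Preprocessing}\label{sec:pre}

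This section proves the following lemma. All its constructions take polynomial time.

\begin{lemma}\label{lem:local}
Given $x\ge0$ with $x(V)=\mu\le 2n$, we can compute a set $G_0$ of $O(\mu)$ vertices, pairwise disjoint sets $V_1,\dots,V_r\subseteq V$, and an integer $k_0=O((\log\log n)^2)$ with the following properties.
\begin{enumerate}
\item Every $x$-deep point $p$ not seen by $G_0$ has $N(p)\subseteq V_i$ for some $i$.
\item For each $i$, some $k_0$ vertices see all $x$-deep points $p$ with $N(p)\subseteq V_i$.
\end{enumerate}
\end{lemma}

A set $M$ of vertices, called \emph{marks}, cuts the boundary into open arcs, called \emph{fragments}. A generic point $p$ is \emph{$M$-wide} if $N(p)$ meets at least nine fragments.

\subsection{Guarding the Points That See a Diagonal}

All guards other than marks and endpoints of diagonals come from the next observation and its mirror image.

\begin{claim}\label{cl:wrap}
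Let $p$ be generic, let $w$ be right-hidden by $a$, let $u$ be a vertex, and let $S$ be a set of vertices containing $a$. Suppose that $\pi(u,w)$ contains a point $s$ such that
\begin{itemize}
\item $p$ sees $s$, and either $s=p$ or $s$ is strictly to the right of the directed line $pa$;
\item no vertex of $S$ comes before $s$ on $\pi(u,w)$.
\end{itemize}
Then $p$ sees the first vertex of $S$ on $\pi(u,w)$.
\end{claim}
\begin{proof}
We show that $\pi(s,w)$ passes through $a$. For $s=p$ this is (V4). Otherwise, by (V2), the path $\pi(s,a)$ lies in the triangle $psa$ and is seen by $p$. Near $a$, the exterior of $P$ is a wedge that splits the right side of the line $pa$ into two sectors. The near sector is adjacent to the segment $pa$, and the far sector belongs to the hidden pocket. So $\pi(s,a)$ arrives through the near sector or along $pa$, while $\pi(a,w)$ leaves through the far sector. The two paths form an angle less than $\pi$ at $a$ that contains the exterior wedge. Their concatenation is therefore locally shortest, and it equals $\pi(s,w)$ by (V1).

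Since $a\in S$, the first vertex of $S$ on $\pi(u,w)$ lies on $\pi(s,a)$, which $p$ sees.
\end{proof}

\begin{lemma}\label{lem:door}
Let $d$ be a diagonal whose endpoints belong to $M$. We can find at most $5|M|$ vertices that see every $M$-wide point that sees a point of $d$.
\end{lemma}
\begin{proof}
We take all the marks. Consider each of the two polygons $Q$ into which $d$ cuts $P$, and name the endpoints of $d$ so that $Q$ is bounded by $d$ and $[\alpha,\omega]$. For every fragment $(u,v)$ in $[\alpha,\omega]$ we take four more guards:
\begin{center}
\begin{tabular}{ll}
(a) the first vertex of $[u,v]$ on $\pi(\alpha,v)$; & (a$'$) the first vertex of $[u,v]$ on $\pi(\omega,u)$;\\
(b) the first vertex of $[v,\omega]$ on $\pi(u,\omega)$; & (b$'$) the first vertex of $[\alpha,u]$ on $\pi(v,\alpha)$.
\end{tabular}
\end{center}
Reflecting the plane exchanges (a) with (a$'$) and (b) with (b$'$).

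Let $p$ be $M$-wide and see a point of $d$. We may assume that $p$ sees no mark. For one of the two sides $Q$, the set $N(p)$ meets at least five fragments in $[\alpha,\omega]$. Let $F_1,F_2,\dots$ be the fragments there that it meets, in order.

\emph{Case 1: $p\notin Q$.} Let $a$ be the last vertex of $N(p)$ in $F_2$ and $b$ the first in $F_3$. They are consecutive in $N(p)$. By (V4), either the final endpoint of $F_2$ is right-hidden by $a$, or the initial endpoint of $F_3$ is left-hidden by $b$. By symmetry assume the former, and write $F_2=(u,v)$. (The mirror argument uses $F_4$ in place of $F_1$.)

Choose $f\in N(p)\cap F_1$. The segments $pf$ and $pa$ enter $Q$ through $d$, and their parts in $Q$ are disjoint chords. As $f$ precedes $a$, the segment $pf$ crosses $d$ closer to $\alpha$. Seen from $p$, the segment $d$ runs counterclockwise from $\alpha$ to $\omega$. Hence the chord $pf\cap Q$ is strictly to the right of the line $pa$. This chord separates $\alpha$ from $[u,v]$ in $Q$, so $\pi(\alpha,v)$ meets it before reaching $[u,v]$. By Claim~\ref{cl:wrap}, $p$ sees guard (a) of $F_2$.

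\emph{Case 2: $p\in Q$.} We work in the polygon $Q$, of which $d$ is an edge. Let $a$ be the last and $b$ the first vertex in $[\alpha,\omega]$ seen by $p$. Then $b$ follows $a$ cyclically, and the edge that $p$ sees between them is $d$. By (V4), $\omega$ is right-hidden by $a$ and $\alpha$ is left-hidden by $b$.

Choose $f\in N(p)\cap F_3$. The counterclockwise angles at $p$ from $b$ to $f$ and from $f$ to $a$ add up to less than $2\pi$. By symmetry assume that the second is less than $\pi$. Write $F_4=(u,v)$ and choose $f'\in N(p)\cap F_4$. Since $F_5$ exists, $a\in[v,\omega]$. By (V3), both $f$ and $f'$ are strictly to the right of the line $pa$, and the path $fpf'$ separates $u$ from $[v,\omega]$. So $\pi(u,\omega)$ meets this path before reaching $[v,\omega]$. By Claim~\ref{cl:wrap}, $p$ sees guard (b) of $F_4$.
\end{proof}

\begin{lemma}\label{lem:wide}
For any set $M$ of $m$ marks, we can find $O(m\log m)$ vertices that see all $M$-wide points.
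\end{lemma}
\begin{proof}
If $m\le8$, there are no such points. Otherwise triangulate $P$. Direct each diagonal towards a side whose open boundary arc has more than $m/2$ marks, if there is such a side. The dual graph is a tree, so some triangle has no outgoing diagonal. Take the vertices of this triangle as guards. Apply Lemma~\ref{lem:door} to each of its sides that is a diagonal, with the endpoints of that side added to $M$. This uses $O(m)$ guards.

An $M$-wide point that is still unseen lies in one of the at most three polygons cut off by the triangle, and sees only that polygon. It is wide there, if we use the marks on the corresponding arc together with the two ends of the arc. We recurse on each of these polygons that has $m_i\ge9$ marks. We have $m_i-4\le(m-4)/2$. Also $\sum_i(m_i-4)\le m-4$: for at most two calls this follows from the previous inequality, and for three it follows from $\sum_i m_i\le m+6$. So there are $O(\log m)$ levels of recursion, each using $O(m)$ guards.
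\end{proof}

Given $x$ with $x(V)=\mu\ge1$, we define its \emph{fine marks} as follows. Mark any vertex, and walk once around the boundary. Mark the current vertex whenever the mass collected since the last mark, including that vertex, reaches $1/64$. There are at most $64\mu+1$ marks, and every fragment has mass less than $1/64$. So each $x$-deep point sees a mark or is wide, and Lemma~\ref{lem:wide} shows that
\begin{equation}\label{eq:log}
O(\mu\log(2\mu))\text{ vertices suffice to see all $x$-deep points.}
\end{equation}

\subsection{Splitting the Polygon}

\begin{lemma}\label{lem:split}
Let $x(V)=\mu\ge1$. We can find $O(\mu)$ guards, a subdivision of $P$ by diagonals into polygons $R$, and pairwise disjoint sets $V_R$ of vertices of $R$ with $x(V_R)=O(\log(2\mu))$, such that every $x$-deep point $p$ not seen by the guards has $p\in R$ and $N(p)\subseteq V_R$ for some $R$.
\end{lemma}
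\begin{proof}
Let $M$ be the fine marks. Give each mark load $1$ and every other vertex $v$ load $x_v$. The total load is at most $66\mu$. Triangulate $P$ and assign each vertex to one triangle containing it, so that every triangle has load at most $3$. Let $L=\lceil\log_2(66\mu)\rceil$. Root the dual tree at a leaf and process it from the bottom up, cutting the edge above a node whenever the uncut load in its subtree is at least $L$. This makes at most $66\mu/L$ cuts. We call the corresponding diagonals \emph{doors}. They divide $P$ into regions of load at most $2L+3$.

Let $D$ be the set of door endpoints. A vertex outside $D$ belongs to just one region. Let $V_R$ consist of the vertices of $R$ outside $M\cup D$, and let $M_R$ consist of the marks of $R$ outside $D$. Then $x(V_R)$ and $|M_R|$ are at most $2L+3$. The guards are:
\begin{itemize}
\item the vertices of $M\cup D$;
\item the guards of Lemma~\ref{lem:wide} for the marks $D$;
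\item for each region $R$ and each door $d$ of $R$, the guards of Lemma~\ref{lem:door} for $d$, using as marks $M_R$ and the endpoints of $d$.
\end{itemize}
The second group has size $O(|D|\log|D|)=O(\mu)$. The third has $O(L)$ guards per door, hence $O(\mu)$ in all.

Let $p$ be $x$-deep and unseen. If there are no doors, the conclusion is immediate. Otherwise $p$ is not $D$-wide, so $x(N(p)\cap A)\ge1/8$ for some fragment $A$ of $D$. The arc $A$ lies on the boundary of a single region $R$. Each component of $A\setminus M$ has mass less than $1/64$, so $N(p)$ meets at least nine of them. Thus $p$ is wide for the marks used at every door of $R$. Since $p$ is unseen, it sees no point of any door of $R$. As $p$ does see a vertex in $A$, it lies in $R$ and sees nothing outside $R$. Hence $N(p)\subseteq V_R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
If $\mu<1$, there are no deep points. Otherwise apply Lemma~\ref{lem:split}. Then apply it again inside every region $R$ with $x(V_R)\ge1$, with $x$ set to zero outside $V_R$. Every deep point left by the first round is generic and deep in its region. The second round uses $O(\sum_R x(V_R))=O(\mu)$ guards. Intersect each vertex set produced inside $R$ with $V_R$, and call the resulting sets $V_1,\dots,V_r$. They are disjoint, they satisfy Part~1, and $x(V_i)=O(\log\log n)$. Part~2 follows by applying \eqref{eq:log} to the restriction of $x$ to $V_i$.
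\end{proof}

\section{Rounding Algorithm}\label{sec:round}

For weights $y$ on the targets and a set $A$ of vertices, let $y[A]$ be the total weight of the targets seen by $A$. The small subproblems are handled by the following lemma, which is proved in Section~\ref{sec:small}.

\begin{lemma}\label{lem:small}
Given targets $X$ with profits $c$ and a budget $k$, let $\ell=\max\{16,k,\lceil\log_2|X|\rceil\}$. In time $\ell^{O(k)}$ times a polynomial in the input length, we can find a set $A$ of at most $500k$ vertices such that $c[A]\ge c[O]$ for every set $O$ of at most $k$ vertices.
\end{lemma}

For $k\le k_0$ we have $\ell^{O(k)}=2^{O((\log\log(n+|X|))^3)}$, so the running time is polynomial.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $K\ge1$. We try $k=1,2,\dots,n$ in turn. For each $k$ we run the ellipsoid method on the polytope $\{x\in[0,1]^V: x(V)\le k\}$, and answer a query point $x$ in this polytope as follows.
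\begin{enumerate}
\item Apply Lemma~\ref{lem:local} to $2x$. Let $X_0$ be the $2x$-deep targets seen by $G_0$. For $1\le i\le r$, let $X_i$ be the other $2x$-deep targets with $N(p)\subseteq V_i$. The remaining targets form the \emph{shallow} set $X_{\rm sh}$, and they have $x(N(p))<1/2$.
\item For each $i\ge1$ and $0\le j\le k_0$, apply Lemma~\ref{lem:small} to $X_i$ with budget $j$. By dynamic programming, choose budgets $j_i$ with $\sum_i j_i\le k$ that maximize the sum $B$ of the profits obtained. Let $G_1$ be the union of the chosen solutions.
\item Find a set $G_2$ of at most $2k$ vertices that sees profit at least $\sum_{p\in X_{\rm sh}}c_p\,x(N(p))$ in $X_{\rm sh}$.
\item If $G_0\cup G_1\cup G_2$ meets the quota, output it and stop. Otherwise return the following inequality in the variables $x'$:
\begin{equation}\label{eq:cut}
\sum_{p\in X_{\rm sh}}c_p\,x'(N(p))\ \ge\ K-c(X_0)-B .
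\end{equation}
\end{enumerate}

For Step 3, make $2k$ independent draws, each giving $v$ with probability $x_v/k$ and nothing with the remaining probability. A target with $x(N(p))=t\le1/2$ is seen with probability at least $1-e^{-2t}\ge t$. The method of conditional expectations then gives $G_2$.

Any output has $O(k)$ vertices. If there is no output, then $x$ violates \eqref{eq:cut}, because the three sets see profit at least $c(X_0)+B+\sum_{p\in X_{\rm sh}}c_p\,x(N(p))$. The coefficients of \eqref{eq:cut} are integers of polynomial length.

Now let $k=\OPT$ and let $O$ be an optimal solution. Only $O\cap V_i$ can see targets of $X_i$, and the sets $V_i$ are disjoint. So the budgets $j_i=\min\{|O\cap V_i|,k_0\}$ are allowed in Step 2. With these budgets we obtain at least as much profit in each $X_i$ as $O$ does. When $j_i=k_0$, this uses Part~2 of Lemma~\ref{lem:local}. Hence $O$ sees profit at least $K-c(X_0)-B$ in $X_{\rm sh}$, and its incidence vector satisfies \eqref{eq:cut}. The returned inequalities therefore always have a common solution in the polytope. By (T2), the algorithm stops after polynomially many queries, with $k\le\OPT$.
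\end{proof}

\subsection{Algorithm for Small Budgets}\label{sec:small}

The proof of Lemma~\ref{lem:small} uses no geometry except (T1). In that generality some loss in the budget is unavoidable: a parameterized ratio below $2$ is W[1]-hard at VC-dimension seven \cite{KSSU}.

We start with a solution that loses a small fraction of the profit. Parameterized schemes of this kind are due to Badanidiyuru, Kleinberg and Lee \cite{BKL}, with improvements in \cite{BCM,KSSU}. Tripling the budget lets us reach the accuracy $\delta=1/\ell$ within our time bound. We assume $k\ge1$.

\begin{claim}\label{cl:oracle}
Given weights $y\ge0$ on $X$, let $y^*=\max_{|O|\le k}y[O]$. Within the time bound of Lemma~\ref{lem:small}, we can find $A$ with $|A|\le3k$ and $y[A]\ge(1-\delta)y^*$.
\end{claim}
\begin{proof}
Assume $y^*>0$, and let $O$ attain it. Put $h=4\ell$. Run $hk$ steps of the greedy algorithm, which always adds a vertex seeing the most new weight, and divide the chosen vertices into $h$ blocks of $k$. Let $Y$ be the set of targets they see, and let $u$ be the weight that $O$ sees outside $Y$. Every step gains at least $u/k$, so $hu\le y(Y)\le hy^*$.

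Choose a maximal set $V'$ of vertices whose visible subsets of $Y$ pairwise differ by weight more than $\delta\,y(Y)/(2hk)$. By (T1), $|V'|=\ell^{O(1)}$. Find by enumeration the best set $A_0$ of at most $k$ vertices of $V'$. Replacing each vertex of $O$ by a closest one in $V'$ shows that
\[
y[A_0]\ge y^*-u-\delta y^*/2 .
\]
We return $A_0$ together with the two blocks that add the most to it. This suffices if $u\le\delta y^*/2$. Otherwise $y(Y)\ge hu>2y^*$, so the part of $Y$ not seen by $A_0$ has weight at least $y(Y)/2\ge hu/2$. Some two of the $h$ blocks then add weight at least $u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Let $O$ maximize $c[O]$ among sets of at most $k$ vertices. Given an integer $T\ge1$, the procedure below either fails or finds $500k$ vertices with profit at least $T$. It does not fail if $T\le c[O]$. Binary search on $T$ then proves the lemma.

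\emph{A distribution over solutions.} We follow the method of Carr and Vempala \cite{CV}. With $A$ ranging over sets of at most $3k$ vertices, consider the LP
\[
\max\sum_p c_pz_p:\qquad (1-\delta)z_p\le\sum_{A\text{ sees }p}\lambda_A,\quad \sum_A\lambda_A=1,\quad \lambda\ge0,\quad 0\le z\le1 ,
\]
and its dual
\[
\min\ t+\sum_p u_p:\qquad u_p+(1-\delta)y_p\ge c_p,\quad t\ge y[A]\ \text{ for all }A,\quad u,y\ge0 .
\]
Run the ellipsoid method on the dual with the added constraint $t+\sum_pu_p\le T-1/2$. At a point that satisfies all the constraints not indexed by sets $A$, compute $A$ by Claim~\ref{cl:oracle}. If $y[A]>t$, return its constraint, and otherwise fail. When $T\le c[O]$ we never fail, since
\[
y[A]\ge(1-\delta)y[O]\ge c[O]-\sum_pu_p>t .
\]
If the run does not fail, then by (T2) we obtain polynomially many sets $A$ whose constraints make the system infeasible. By duality, the primal restricted to these sets has a solution $(\lambda,z)$ of value greater than $T-1/2$, and we compute it. Call a target \emph{heavy} if $z_p\ge1-\delta$, and \emph{light} otherwise.

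\emph{Light targets.} Two independent samples from $\lambda$ see $p$ with probability at least $1-(1-(1-\delta)z_p)^2$. This is a concave function of $z_p$. It vanishes at $0$, and it is at least $1-4\delta^2\ge1-\delta$ at $1-\delta$. So it is at least $z_p$ for every light target. The best pair of sets in the support of $\lambda$ therefore sees light targets of profit at least $\sum_{p\text{ light}}c_pz_p$.

\emph{Heavy targets.} A sample from $\lambda$ misses a given heavy target with probability at most $2\delta$. We choose $A_1,\dots,A_{\ell^2}$ from the support by reweighting. Let $m_p$ be the number of sets chosen so far that miss $p$, and choose the next set to minimize $\sum_{p\text{ heavy}}2^{m_p}$. Each step multiplies this sum by at most $1+2\delta$. At the end $2^{m_p}\le|X|e^{2\ell}\le2^{4\ell}$. So each heavy target is missed by at most a fraction $4/\ell\le\ell^{-1/2}$ of the sets $A_j$.

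The union $U$ of these sets has at most $3\ell^3$ vertices. Group the heavy targets by $N(p)\cap U$. By (T1) there are at most $(4\ell^3)^{23}<\ell^{81}$ groups, and each $A_j$ sees all of a group or none of it. For any collection of groups, some $A_j$ misses at most a fraction $\ell^{-1/2}$ of them. Hence $162$ greedily chosen sets $A_j$ see all heavy targets.

In all we use at most $164\cdot3k\le500k$ vertices. Their profit is an integer and is at least $\sum_pc_pz_p>T-1/2$.
\end{proof}

\section{The Integrality Gap}\label{sec:gap}

For the upper bound in Theorem~\ref{thm:gap}, let $x$ be an optimal LP solution, of value $\mu\le\OPT$. Iterate Lemma~\ref{lem:split} as in the proof of Lemma~\ref{lem:local}. Each round uses $O(\mu)$ guards. After $O(\log^*\mu)$ rounds every part has mass $O(1)$, and \eqref{eq:log} finishes the parts of mass at least $1$ with $O(\mu)$ more guards.

For the lower bound we build a terrain with many thin lines of sight, each passing just below several peaks, and put a small notch at the start of each line.

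\subsection{Configurations of Beams}

A \emph{configuration} is a finite set of points with distinct abscissae, divided into \emph{sites} and \emph{posts}, together with a collection of beams. A \emph{beam} consists of a site $q$ and a nondegenerate closed interval $W$ of slopes, called its \emph{window}. It \emph{contains} the points to the right of $q$ whose slope from $q$ lies in $W$. We require the following of each beam.
\begin{itemize}
\item The points it contains are posts. Their slopes from $q$ lie in the interior of $W$ and increase strictly from left to right.
\item Every other point with abscissa between $q$ and one of these posts has slope from $q$ below $W$.
\end{itemize}
These conditions are preserved by small perturbations of the points.

The double induction below follows the pattern of the Hart--Sharir and Wiernik--Sharir constructions \cite{HS,WS}. Such sequences have also been used to build superlinear pseudo-visibility graphs, in which sight lines need not be straight \cite{AK}.

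\begin{lemma}\label{lem:beams}
For all integers $C,m\ge0$ and $d\ge1$, reals $\sigma_0<\dots<\sigma_m$, and $\varepsilon>0$, there is a configuration with the following properties.
\begin{enumerate}
\item The number of sites is a positive multiple of $d$. Each site has $m$ beams, and the window of the $j$th lies in $(\sigma_j-\varepsilon,\sigma_j+\varepsilon)$.
\item The slope between any two points is less than $\sigma_m+\varepsilon$.
\item Each beam contains exactly $C$ posts, each post is in exactly $d$ beams, and two beams share at most one post.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $2\varepsilon<\sigma_j-\sigma_{j-1}$ for all $j$, so that the windows at a site are disjoint. If $C=0$ or $m=0$, take $d$ sites on a line of slope $\sigma_0$, no posts, and any admissible windows. Otherwise we use induction on $C$, and for fixed $C$ on $m$. Write $\sigma=\sigma_m$.

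\emph{The two ingredients.} Let $\mathcal L$ be a configuration for $(C,m-1)$, with slopes $\sigma_0,\dots,\sigma_{m-1}$ and tolerance $\varepsilon$. Let its sites be $(a_t,b_t)$ for $1\le t\le f$, from left to right. Choose $\rho>0$ such that moving each site vertically by less than $\rho$ preserves all its properties. The numbers $\tau_t=\sigma a_t-b_t$ increase with $t$, since all slopes in $\mathcal L$ are less than $\sigma$.

Let $\mathcal G$ be a configuration for $(C-1,f)$ with slopes $\tau_1-1,\tau_1,\dots,\tau_f$, with tolerance less than $\rho/2$ and disjoint windows at each site. For each site $q$ of $\mathcal G$ and each $t$, choose $s_{q,t}$ in the interior of the $t$th window at $q$, below the slopes of the posts in that beam. Now apply the map $(a,b)\mapsto(a,\sigma a+\eta b)$ to $\mathcal G$, which turns a slope $s$ into $\sigma+\eta s$. We will take $\eta$, then $\theta$, and then $\theta'$ to be sufficiently small positive numbers. In particular, all slopes and windows of $\mathcal G$ are now within $\varepsilon/2$ of $\sigma$.

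\emph{Replacing the sites.} We replace each site $q$ of $\mathcal G$ by a cluster with two parts. Use coordinates with $q$ at the origin.

The first part is a copy of $\mathcal L$. Move its $t$th site to height $\sigma a_t-s_{q,t}(1-\eta a_t)$, which is a move by less than $\rho$. Then apply the homothety $(a,b)\mapsto(-\theta,-\theta\sigma)+\theta\eta(a,b)$. The image of $(a,b)$ lies to the left of $q$, and its slope to $q$ is
\[
\sigma+\eta\,\frac{\sigma a-b}{1-\eta a}.
\]
This is within $\varepsilon/2$ of $\sigma$, and for the $t$th site it equals $s^*_t=\sigma+\eta s_{q,t}$.

The second part is a \emph{cap} of $f/d$ new posts within distance $\theta'$ of $q$. Divide $s^*_1<\dots<s^*_f$ into consecutive groups of $d$. The cap is a strictly concave chain with one edge slope in each gap between consecutive groups. Thus each group has its own post, which is the unique maximizer of $b-s^*_ta$ over the points $(a,b)$ of the cap, for every $t$ in the group. The slope from the $t$th site to a cap point $(a,b)$ is $s^*_t+(b-s^*_ta)/(a+\Delta_t)$, where $\Delta_t=\theta(1-\eta a_t)$. For small $\theta'$, the post of the group therefore has strictly the largest slope from this site among the cap points, and that slope is arbitrarily close to $s^*_t$.

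\emph{The beams.} Every site of the copy keeps its $m-1$ beams. They are unaffected by points outside the copy: those to the right of the site lie to the right of the whole copy, at slopes greater than $\sigma-\varepsilon$.

The $t$th site also inherits the $t$th beam of $q$. We keep the upper end of its window and raise the lower end to just below the slope of the post of its group, above the slopes of all other cap points. Slopes from this site to points outside the cluster are arbitrarily close to the corresponding slopes from $q$ in $\mathcal G$. Slopes within the copy are less than $\sigma-\varepsilon$. So this is a valid beam, and it contains the new post followed by the $C-1$ old ones.

Properties 1 and 2 follow, and every post is in $d$ beams. Two beams inherited from the same site share no old post, since their windows are disjoint. Two beams inherited from different sites share no new post. Beams within a copy share posts only with one another. This proves Property~3.
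\end{proof}

\subsection{From Beams to a Polygon}

We use the following consequence of the hypergraph container theorem (\cite[Corollary 3.6]{ST}; see also \cite{BMS}). For all $C\ge2$, $\Delta$ and $\xi>0$ there is a $d_0$ with this property. Suppose that a $C$-uniform hypergraph on $N$ vertices has average degree at least $d_0$, and that each pair of vertices is in at most $\Delta$ edges. Then there are at most $2^{\xi N}$ vertex sets, called \emph{containers}, such that each spans at most a fraction $\xi$ of the edges and every independent set lies in one of them. Our use of it is modelled on the list colouring bound in \cite{ST}.

Fix an even $C\ge2$. Take a configuration from Lemma~\ref{lem:beams} with $m=1$ and with $d$ sufficiently large in terms of $C$. Let $\nu$ be its number of posts, so that $\nu>d$. We identify a beam with its set of posts. For a set $R$ of posts, call a beam $e$ \emph{active} if $|e\cap R|=C/2$.

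\begin{lemma}\label{lem:hit}
There is a set $R$ such that every $H\subseteq R$ meeting all active beams has $|H|>\nu/16$.
\end{lemma}
\begin{proof}
Form a hypergraph on the pairs $(v,i)$, where $v$ is a post and $i\in\{0,1\}$. For each beam $e$ and each $J\subseteq e$ of size $C/2$, it has the edge $(J\times\{1\})\cup((e\setminus J)\times\{0\})$. All degrees are at least $d$, and each pair is in at most $2^C$ edges. Take containers with $\xi=\min\{2^{-C-2},1/(512C^2)\}$. For a container $\Gamma$, let $Y_i=\{v:(v,i)\notin\Gamma\}$.

Put each post into $R$ independently with probability $1/2$. By Hoeffding's inequality, the bound
\begin{equation}\label{eq:half}
\bigl|\,|Y_i\cap R|-|Y_i|/2\,\bigr|\le\nu/(16C)
\end{equation}
fails for a given $\Gamma$ and $i$ with probability at most $2e^{-\nu/(128C^2)}$. There are at most $2\cdot2^{2\xi\nu}$ such choices, so we can fix $R$ for which \eqref{eq:half} always holds.

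Suppose that $H\subseteq R$ meets all active beams and $|H|\le\nu/16$. The set $\{(v,0):v\notin R\}\cup\{(v,1):v\in R\setminus H\}$ is independent, so it lies in a container $\Gamma$. For this container, $Y_0\subseteq R$ and $Y_1\cap R\subseteq H$. By \eqref{eq:half}, $|Y_0|\le\nu/(8C)$ and $|Y_1|\le\nu/4$. All posts are in equally many beams. Hence at most $1/8$ of the beams meet $Y_0$, and at most half have more than $C/2$ posts in $Y_1$. Each remaining beam gives an edge inside $\Gamma$. So $\Gamma$ spans at least a fraction $\frac38\,2^{-C}>\xi$ of the edges, a contradiction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:gap}]
Keep the sites and the posts of $R$. Make them the peaks of a terrain by inserting a very deep valley vertex between consecutive points and at both ends. Close the terrain with two vertical walls and a horizontal ceiling. If the ceiling is high enough, its left endpoint $o$ sees the whole polygon. For an active beam $(q,W)$, consider the closed cone of rightward rays from $q$ with slopes in $W$. When the valleys are deep enough and the ceiling is high enough, the only vertices in this cone other than $q$ are the $C/2$ remaining posts of the beam. They are interior to the cone, and the open segments from $q$ to them lie strictly above the terrain.

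For each active beam, choose a point $p$ very close to $q$ and just below the edge that descends to the right from $q$. Translate the cone so that its apex is $p$. The edge cuts a small triangle from this cone, and we add that triangle to the polygon as a \emph{notch}. We choose the notches pairwise disjoint and so small that the polygon stays simple. By convexity of the cone and by continuity, every point of a notch sees the $C/2$ posts of its beam. The apex $p$ sees only points of its cone, so the only vertices it sees are these posts and the three vertices of its own notch.

Setting $x_o=1$ and $x_v=2/C$ for $v\in R$ gives a feasible LP solution of value at most $1+2\nu/C\le3\nu/C$. On the other hand, a guard set must see every apex. Replace each of its notch vertices by a post of $R$ in the corresponding beam. The posts in the resulting set meet all active beams, so by Lemma~\ref{lem:hit} there are more than $\nu/16$ guards. The gap is at least $C/48$, and $C$ was arbitrary.
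\end{proof}

For the measure $x/x(V)$ and $\varepsilon=1/x(V)$, every $\varepsilon$-net in this polygon is a guard set, and so has size at least $C/(48\varepsilon)$. Hence the nets of \cite{KK} cannot be improved to size $O(1/\varepsilon)$.

\end{document}
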